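\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[margin=29mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathbf e}\newcommand{\dd}{\,\mathrm d}
\newcommand{\dimF}{\dim_{\mathrm F}}\newcommand{\dimH}{\dim_{\mathrm H}}
\newtheorem{theorem}{Theorem}[section]\newtheorem{lemma}[theorem]{Lemma}\newtheorem{proposition}[theorem]{Proposition}\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title[Fourier dimension of self-similar sets]{Separating the Fourier dimension of self-similar sets\protect\\from their Hausdorff dimension}
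\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a self-similar set on the line or in the plane is never a Salem set, unless its Hausdorff dimension is zero or that of the ambient space. No separation or arithmetic hypothesis is needed. The same holds for self-similar measures, and in every dimension when the linear parts of the similarities commute. For the symmetric Cantor set of ratio $\xi$, the Fourier dimension is at most a constant times $\xi^2/\log(1/\xi)$, and this order is attained for almost every $\xi$. The upper bounds come from a Gaussian weight on a lattice of high rank, which is stable under translation by vertices of the unit cube and is compared with the Fourier decay at one well-chosen scale. A count of integer sequences of small energy gives the almost-sure lower bound.
\end{abstract}
\maketitle

\section{Introduction}
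The Hausdorff dimension of a compact set limits the rate at which the Fourier transform of a measure on it can decay. For a Borel probability measure $\nu$ on $\R^d$, write $\widehat\nu(q)=\int\e(q\cdot x)\dd\nu(x)$, where $\e(x)=\exp(2\pi ix)$. The Fourier dimensions of $\nu$ and of a compact set $E\subset\R^d$ are
\[
\dimF\nu=\sup\Bigl\{\beta\in[0,d]:\sup_q|q|^\beta|\widehat\nu(q)|^2<\infty\Bigr\},\qquad
\dimF E=\sup_{\nu(E)=1}\dimF\nu.
\]
One always has $\dimF E\le\dimH E$, and $E$ is a \emph{Salem set} if equality holds; see \cite{Mattila}.

Salem obtained such sets of every dimension in $(0,1)$ from a random Cantor construction in which the number of pieces grows with the generation \cite{Salem}. Further examples are Brownian images \cite{KahaneBook}, sets of well approximable numbers \cite{Kaufman,FH}, and the recent deterministic Moran sets of \cite{LSX,FWZ}. None of these constructions repeats one finite system of similarities at every scale. The simplest sets which do so are
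\begin{equation}\label{eq:cantor}
E_\xi=\Bigl\{\sum_{k\ge1}z_k\xi^k:z_k\in\{0,1\}\Bigr\},\qquad 0<\xi<\tfrac12.
\end{equation}
If $1/\xi$ is a Pisot number, then $E_\xi$ is a set of uniqueness \cite{KS}, and so has Fourier dimension zero. Outside arithmetic situations of this kind, the transform of a non-atomic self-similar measure on the line tends to zero \cite{LS,Bremont,VY}. For most parameters it does so at a power rate \cite{Erdos,Kahane,Solomyak}; see \cite{Sahlsten} for a survey.

These results leave the question whether a self-similar set of fractional dimension can be a Salem set. As far as we know, it has been open even for the sets $E_\xi$. A negative answer has to cover every measure on the set, and such a measure need not have any product structure.

\begin{definition}\label{def:system}
A \emph{self-similar system} on $\R^d$ consists of maps $f_i(x)=A_ix+a_i$, $1\le i\le m$, where $A_i$ is $\rho_i\in(0,1)$ times an orthogonal matrix. Its \emph{self-similar set} is the nonempty compact set $E=\bigcup_if_i(E)$. Its \emph{self-similar measures} are the probability measures $\mu=\sum_ip_i(f_i)_*\mu$, where $(p_i)$ is a probability vector. Put
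\[
g_L=\#\{A_{i_1}\cdots A_{i_L}:1\le i_1,\ldots,i_L\le m\}.
\]
The system has \emph{subexponential growth} if $\log g_L=o(L)$.
\end{definition}
Every system on $\R$ or $\R^2$ has subexponential growth, and so does every system whose matrices commute (Lemma~\ref{lem:geometry}). The next theorem therefore answers the question on the line and in the plane.

\begin{theorem}\label{thm:main}
Let $E\subset\R^d$ be the self-similar set of a system of subexponential growth. If $0<\dimH E<d$, then
\[
\dimF E<\dimH E.
\]
More precisely, there is $c>0$ such that $\nu(E)=0$ for every probability measure $\nu$ on $\R^d$ with $\dimF\nu>\dimH E-c$. Moreover, every self-similar measure $\mu$ of the system with $0<\dim\mu<d$ satisfies $\dimF\mu<\dim\mu$.
\end{theorem}
Here $\dim\mu$ is the almost everywhere constant local dimension of $\mu$. Arbitrary overlaps are allowed. The constant $c$ is explicit, but it cannot be chosen independently of the system: by Proposition~\ref{prop:near}, the Fourier dimensions of self-similar subsets of $\R$ of Hausdorff dimension $s\in(0,1)$ have supremum $s$. Theorem~\ref{thm:main} says that this supremum is not attained.

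For the sets \eqref{eq:cantor}, whose Hausdorff dimension is $\log2/\log(1/\xi)$, we determine the order of magnitude of the Fourier dimension.
\begin{theorem}\label{thm:cantor}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item For every $\xi\in(0,1/2)$,
\[
\dimF E_\xi\le\Bigl(\frac\pi2+C\xi\Bigr)\frac{\xi^2}{\log(1/\xi)}.
\]
\item For Lebesgue almost every $\xi\in(0,1/2)$,
\[
\dimF E_\xi\ge\Bigl(\frac\pi{2e}-C\xi\Bigr)\frac{\xi^2}{\log(1/\xi)}.
\]
\item If $1/\xi>2$ is a Salem number, then $\dimF E_\xi=0$.
\end{enumerate}
\end{theorem}
The sets in (3) are sets of multiplicity. It was known that their natural measure has no power decay \cite{Kahane,PSS}; part (3) extends this to all measures on them.

The method starts from the Gaussian sampling estimate of Vlas\'ak \cite[Lemma 4.1]{V}. That estimate averages over the frequencies $q$ for which $(qt_1,\ldots,qt_n)$ is close to an integer vector, with a Gaussian weight. The resulting loss on the sums $\sum z_kt_k$ depends on the Euclidean length of the digit vector and not on $n$. In \cite{V} the average must reproduce a pseudomeasure. This calls for a small dual Gaussian sum, which is obtained there by taking random increments with ratios of order $k^{-1/2}$.

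We apply the same average to the energy of a positive measure. The dual sum then has a favourable sign and need not be small, so the increments can be arbitrary. The price is that the average may be carried by low frequencies. A maximal choice of scale removes this difficulty. For a general system, we group the cylinders according to the linear parts of blocks of length $L$. Each group lies in the sum of a binary cube and one small copy of $E$. Choosing a group and applying the Gaussian bound costs $e^{o(L)}$ per block, whereas a Salem measure would gain a factor exponential in $L$.

Several other ingredients have precedents. The inequality for shifted Gaussian sums on a lattice is familiar from the work of Banaszczyk \cite{Ban}. Grouping words by the linear parts of blocks is used in \cite{SSS} to disintegrate self-similar measures. Lemma~\ref{lem:energy} is the Erd\H os--Kahane argument \cite{Erdos,Kahane}, combined with a Euclidean count of the kind made in \cite[Lemma 3.3]{V}. Proposition~\ref{prop:near} is Salem's moment computation, with the randomness placed in the digits. We do not use any statement of \cite{V} in the proofs.

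\section{Conventions and standard tools}\label{sec:tools}
\subsection{Gaussian identities}
The Euclidean norm is denoted by $|\cdot|$, and $\|x\|$ is the distance from $x\in\R$ to $\Z$. We say that a probability measure $\nu$ has \emph{decay exponent} $\beta$ if
\begin{equation}\label{eq:decay}
|\widehat\nu(q)|^2\le C_\nu|q|^{-\beta}\qquad(q\ne0)
\end{equation}
for some constant $C_\nu$. This holds whenever $0<\beta<\dimF\nu$.

For $u,\eta>0$, Fourier inversion and Poisson summation give
\begin{align}
e^{-\pi|x|^2/u^2}&=\int_{\R^d}u^de^{-\pi u^2|q|^2}\e(q\cdot x)\dd q\qquad(x\in\R^d),\label{eq:inversion}\\
\sum_{b\in\Z}e^{-\pi\eta b^2}\e(by)&=\eta^{-1/2}\sum_{j\in\Z}e^{-\pi(y-j)^2/\eta}>0\qquad(y\in\R).\label{eq:poisson}
\end{align}
The sum of a nonnegative unimodal function over a coset of $\Z$ is at most its maximum plus its integral. Hence
\begin{equation}\label{eq:theta}
\sum_{b\in\Z}e^{-\pi\eta(b+y)^2}\le1+\eta^{-1/2}\qquad(y\in\R).
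\end{equation}
A change of variable in the Gamma integral gives, for $\beta>0$ and $q\ne0$,
\begin{equation}\label{eq:riesz}
|q|^{-\beta}=c_\beta\int_0^\infty v^{\beta-1}e^{-\pi v^2|q|^2}\dd v,\qquad c_\beta=\frac{2\pi^{\beta/2}}{\Gamma(\beta/2)}.
\end{equation}

\subsection{Covering numbers and self-similarity}\label{sec:cover}
Let $N(K,u)$ be the least number of closed sets of diameter at most $u$ which cover a compact set $K$. We consider the condition
\begin{equation}\label{eq:cover}
N(K,u)\le C_Ku^{-s}\qquad(0<u\le1).
\end{equation}
We use two published theorems, both valid without any separation condition.

First, the upper box dimension of a self-similar set equals its Hausdorff dimension \cite{Falconer}. Thus \eqref{eq:cover} holds for $K=E$ and every $s>\dimH E$.

Second, every self-similar measure $\mu$ is exact dimensional \cite{FengHu}: there is a number $\dim\mu$ such that $\log\mu(B(x,u))/\log u\to\dim\mu$ as $u\to0$, for $\mu$-almost every $x$. Consequently, for $s>\dim\mu$ there are a compact set $K$ with $\mu(K)>0$ and $u_0>0$ such that $\mu(B(x,u))\ge u^s$ for all $x\in K$ and $u\le u_0$. For $u\le u_0$, a $u$-separated subset of $K$ then has at most $(u/3)^{-s}$ points. So this $K$ satisfies \eqref{eq:cover}.

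For a word $w=i_1\cdots i_n$ we write $|w|=n$, $f_w=f_{i_1}\circ\cdots\circ f_{i_n}$ and $A_w=A_{i_1}\cdots A_{i_n}$. We put $\rho_*=\max_i\rho_i$.

\section{Geometry and two almost-sure estimates}\label{sec:geometry}
The first lemma supplies the binary structure needed for Theorem~\ref{thm:main}. The two subsections after it contain the lower bounds, and are not used in the proof of that theorem.

\begin{lemma}\label{lem:geometry}
Let $L,n\ge1$ and $r=nm^L$. The words of length $nL$ can be divided into at most $g_L^n$ classes with the following property. For each class there are an additive map $T:\Z^r\to\R^d$, a set $H\subset\{0,1\}^r$, and a similarity matrix $B$ of ratio at most $\rho_*^{nL}$, such that
\begin{equation}\label{eq:class}
|z-z'|^2\le2n\quad(z,z'\in H),
\end{equation}
and every word $w$ of the class satisfies $f_w(x)=Tz+Bx$ for some $z\in H$ and all $x$.

If the matrices $A_i$ commute, in particular if $d=1$, then $g_L\le(L+1)^m$. If $d=2$, then $g_L\le2(L+1)^{2m}$.
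\end{lemma}
\begin{proof}
Write $w=u_1\cdots u_n$ with $|u_j|=L$. Put two words in the same class if they have the same sequence $(A_{u_1},\ldots,A_{u_n})$. The matrices $B_0=I$ and $B_j=A_{u_1}\cdots A_{u_j}$ depend only on the class, and
\[
f_w(x)=\sum_{j=1}^nB_{j-1}f_{u_j}(0)+B_nx.
\]
Index the coordinates of $\Z^r$ by the pairs $(j,u)$ with $1\le j\le n$ and $|u|=L$. Let $T$ send the basis vector with index $(j,u)$ to $B_{j-1}f_u(0)$, and put $B=B_n$. Associate with $w$ the vector $z$ having ones exactly at the $n$ places $(j,u_j)$. The set $H$ of these vectors satisfies \eqref{eq:class}.

A product of commuting matrices is determined by the number of occurrences of each factor. For $d=2$, identify the plane with $\C$, so that $A_i$ is $\zeta\mapsto c_i\zeta$ or $\zeta\mapsto c_i\bar\zeta$. A product of $L$ such maps is $\zeta\mapsto c\zeta$ or $\zeta\mapsto c\bar\zeta$, where $c$ is a monomial of degree $L$ in the $2m$ numbers $c_i,\bar c_i$. The bounds on $g_L$ follow.
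\end{proof}

\subsection{Energy of a geometric progression}
For $\theta>2$ put
\begin{equation}\label{eq:sigma}
\sigma(\theta)=\frac{\theta-\sqrt e}{\sqrt{2\pi e}\,(\theta+1)^2}.
\end{equation}
\begin{lemma}\label{lem:energy}
For almost every $\theta>2$ and every $\sigma\in(0,\sigma(\theta))$, there is $n_0$ such that
\begin{equation}\label{eq:energy}
\sum_{j=1}^n\|\lambda\theta^j\|^2\ge\sigma^2n\qquad(n\ge n_0,\ 1\le\lambda\le\theta).
\end{equation}
\end{lemma}
\begin{proof}
Fix an interval $I=[\theta_1,\theta_2]\subset(2,\infty)$ and positive numbers $\sigma,R$ with
\begin{equation}\label{eq:R}
(\theta_2+1)^2\sigma<R<\frac{\theta_1-\sqrt e}{\sqrt{2\pi e}}.
\end{equation}
Let $X_n$ be the set of $\theta\in I$ for which the inequality in \eqref{eq:energy} fails at $n$ for some $\lambda\in[1,\theta]$. We show that the measures of the sets $X_n$ are summable. The Borel--Cantelli lemma, applied to all rational choices of $\theta_1,\theta_2,\sigma,R$, then gives the assertion. Implied constants below may depend on $I$.

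Let $\theta\in X_n$, with witness $\lambda$. Write $\lambda\theta^j=M_j+\epsilon_j$, where $M_j\in\Z$ and $|\epsilon_j|\le1/2$. Then $M_j\ge\theta_1^j/2$ for $j\ge1$, and
\[
M_jM_{j+2}-M_{j+1}^2
=-\lambda\theta^j(\epsilon_{j+2}-2\theta\epsilon_{j+1}+\theta^2\epsilon_j)+\epsilon_j\epsilon_{j+2}-\epsilon_{j+1}^2.
\]
Dividing by $M_j$, we obtain
\[
\Delta_j:=M_{j+2}-\frac{M_{j+1}^2}{M_j}
=-(\epsilon_{j+2}-2\theta\epsilon_{j+1}+\theta^2\epsilon_j)+O(2^{-j}).
\]
By Minkowski's inequality and \eqref{eq:R}, for all large $n$,
\begin{equation}\label{eq:Delta}
\Bigl(\sum_{j=1}^{n-2}\Delta_j^2\Bigr)^{1/2}\le(\theta_2+1)^2\sigma\sqrt n+O(1)\le R\sqrt n.
\end{equation}

We count the sequences $(M_1,\ldots,M_n)$ of positive integers which arise in this way. There are $O(1)$ choices for $(M_1,M_2)$. By \eqref{eq:Delta}, each sequence satisfies
\[
1\le e^{n/2}\prod_{j=1}^{n-2}e^{-\Delta_j^2/(2R^2)}.
\]
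When $M_j$ and $M_{j+1}$ are fixed and $M_{j+2}$ varies, $\Delta_j$ runs through part of a coset of $\Z$. Sum the right-hand side successively over $M_n,M_{n-1},\ldots,M_3$, using \eqref{eq:theta} with $\eta=1/(2\pi R^2)$. The number of sequences is thus $O\bigl((\sqrt e(1+\sqrt{2\pi}R))^n\bigr)$.

Each sequence confines $\theta$ to a short interval, since
\[
\Bigl|\theta-\frac{M_n}{M_{n-1}}\Bigr|=\frac{|\epsilon_n-\theta\epsilon_{n-1}|}{M_{n-1}}=O(\theta_1^{-n}).
\]
Finally, $\sqrt e(1+\sqrt{2\pi}R)<\theta_1$ by \eqref{eq:R}. The measure of $X_n$ therefore decays geometrically.
\end{proof}

\subsection{Random digits}
\begin{proposition}\label{prop:near}
Let $0<s'<s<1$. There is a self-similar set $E\subset\R$, with pairwise disjoint pieces $f_i(E)$, such that $\dimH E=s$ and $\dimF E\ge s'$.
\end{proposition}
\begin{proof}
Put $\epsilon=(s-s')/5$ and fix an integer $p\ge1/\epsilon$. Take $m$ so large that $\theta=m^{1/s}$ satisfies $\theta>4m$, $\theta\ge2p+1$ and $\theta^\epsilon\ge p$. Let $\omega_1,\ldots,\omega_m$ be independent, with a common density $\psi\in C_c^\infty((0,1/2))$. Set
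\[
a_i=\frac{i-1+\omega_i}m,\qquad f_i(x)=\frac x\theta+a_i.
\]
The intervals $f_i([0,2])$ are disjoint subsets of $[0,2]$, so $\dimH E=s$. The self-similar measure $\mu$ with equal weights satisfies
\[
\widehat\mu(q)=\prod_{k\ge0}P(q\theta^{-k}),\qquad P(q)=\frac1m\sum_i\e(qa_i).
\]

For $q\ge1$ put $n=\lfloor(1-\epsilon)\log q/\log\theta\rfloor$. Then $|\widehat\mu(q)|^{2p}\le\prod_{k<n}|P(q\theta^{-k})|^{2p}$. On expansion, the product is an average of $m^{2pn}$ terms
\[
\e\Bigl(q\sum_ia_ih_i\Bigr),\qquad h_i=\sum_{k<n}h_{i,k}\theta^{-k},\qquad h_{i,k}\in\Z\cap[-p,p].
\]
The proportion of terms in which every $h_{i,k}$ vanishes is at most $(p!\,m^{-p})^n\le\theta^{-(s-\epsilon)pn}$. In any other term, some $i$ has
\[
|h_i|\ge\theta^{-n}\Bigl(1-\frac p{\theta-1}\Bigr)\ge\frac{\theta^{-n}}2,
\]
and hence $|qh_i|\ge q^\epsilon/2$. By independence and the rapid decay of $\widehat\psi$, the expectation of such a term has modulus at most $|\widehat\psi(qh_i/m)|=O(q^{-p})$. Since $(s-\epsilon)(1-\epsilon)\ge s-2\epsilon$, it follows that
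\[
\EE|\widehat\mu(q)|^{2p}=O(q^{-p(s-2\epsilon)}).
\]

Put $q_j=\sqrt j$. The series $\sum_jq_j^{p(s-2\epsilon)-3}|\widehat\mu(q_j)|^{2p}$ has finite expectation. Almost surely, therefore,
\[
|\widehat\mu(q_j)|^2=O(q_j^{-s+2\epsilon+3/p})=O(q_j^{-s'}).
\]
The function $\widehat\mu$ is Lipschitz, $q_{j+1}-q_j\le1/q_j$, and $|\widehat\mu|$ is even. Thus $\mu$ has decay exponent $s'$.
\end{proof}

\section{A Gaussian kernel estimate}\label{sec:kernel}
Let $T:\Z^r\to\R^d$ be additive and let $\eta>0$. Define a finite positive measure $\kappa$ on $\R^d$ and a number $\Theta=\Theta(T,\eta)$ by
\begin{equation}\label{eq:kappa}
\kappa(W)=\sum_{b\in\Z^r,\ Tb\in W}e^{-\pi\eta|b|^2},\qquad
\Theta=\frac{\kappa(\R^d)}{\kappa(\{0\})}.
\end{equation}
Since $\kappa(\{0\})\ge1$, inequality \eqref{eq:theta} gives
\begin{equation}\label{eq:Theta}
1\le\Theta\le(1+\eta^{-1/2})^r.
\end{equation}
The next lemma produces a kernel which is large at the short vectors of the lattice, but has no more energy than a single bump of width $\delta$. The rank $r$ affects only the range in which $\delta$ is found. No independence of the generators is assumed.

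\begin{lemma}\label{lem:kernel}
Let $0<\beta<\gamma<d$, and let $\nu$ satisfy \eqref{eq:decay}. There is a constant $C_1$, depending only on $C_\nu,\beta,\gamma$, with the following property. For all $r$, $T$, $\eta$ as above and every $\delta_0>0$, there exist a number
\begin{equation}\label{eq:range}
\delta_0\le\delta\le\delta_0\Theta^{1/(d-\gamma)}
\end{equation}
and a continuous function $\Phi:\R^d\to(0,\infty)$ such that
\begin{gather}
\Phi(Tz+y)\ge\exp\bigl(-\pi\eta|z|^2-\pi|y|^2/\delta^2\bigr)\qquad(z\in\Z^r,\ y\in\R^d),\label{eq:lower}\\
\iint\Phi(x-x')\dd\nu(x)\dd\nu(x')\le C_1\delta^\beta.\label{eq:upper}
\end{gather}
\end{lemma}
\begin{proof}
For $u>0$ put
\[
G_u(x)=\sum_{b\in\Z^r}e^{-\pi\eta|b|^2}e^{-\pi|x-Tb|^2/u^2},\qquad F(u)=G_u(0).
\]
We will take $\Phi=G_\delta/F(\delta)$ for a suitable $\delta$.

\emph{Translation by a lattice vector.} Substituting $b=z+c$ and expanding both squares gives
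\[
G_u(Tz+y)=e^{-\pi\eta|z|^2-\pi|y|^2/u^2}\sum_{c\in\Z^r}e^{-\pi\eta|c|^2-\pi|Tc|^2/u^2}e^{\ell(c)},
\]
where $\ell(c)=2\pi(y\cdot Tc/u^2-\eta\,z\cdot c)$. The function $\ell$ is odd and the other factor in the sum is even. We may therefore replace $e^{\ell(c)}$ by $\cosh\ell(c)\ge1$. The sum is at least $F(u)$, which proves \eqref{eq:lower} for any choice of $\delta$.

\emph{The average over frequencies.} Let $t_1,\ldots,t_r$ be the images under $T$ of the basis vectors. By \eqref{eq:poisson},
\[
\widehat\kappa(q)=\prod_{j=1}^r\sum_{b\in\Z}e^{-\pi\eta b^2}\e(b\,q\cdot t_j)>0.
\]
This is a periodized Gaussian evaluated at $(q\cdot t_1,\ldots,q\cdot t_r)$. Since $\kappa$ is symmetric, \eqref{eq:inversion} yields
\begin{equation}\label{eq:Gfourier}
G_u(x)=\int_{\R^d}\widehat\kappa(q)\,u^de^{-\pi u^2|q|^2}\e(q\cdot x)\dd q.
\end{equation}

\emph{The choice of scale.} The function $F$ is continuous, and $\kappa(\{0\})\le F\le\kappa(\R^d)$. Since $\gamma<d$, the function $u^{\gamma-d}F(u)$ attains its maximum over $[\delta_0,\infty)$ at some point $\delta$. Comparison with $u=\delta_0$ gives
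\[
\delta^{\gamma-d}\kappa(\R^d)\ge\delta_0^{\gamma-d}\kappa(\{0\}),
\]
which is \eqref{eq:range}. Comparison with larger $u$ gives
\begin{equation}\label{eq:record}
(\delta/u)^dF(u)\le(\delta/u)^\gamma F(\delta)\qquad(u\ge\delta).
\end{equation}

\emph{The energy.} For $v>0$ write $u(v)=(\delta^2+v^2)^{1/2}$. All integrands below are nonnegative, so the order of integration may be changed:
\begin{align*}
\iint G_\delta(x-x')\dd\nu(x)\dd\nu(x')
&\stackrel{\eqref{eq:Gfourier}}{=}\int\widehat\kappa(q)\,\delta^de^{-\pi\delta^2|q|^2}|\widehat\nu(q)|^2\dd q\\
&\stackrel{\eqref{eq:decay},\eqref{eq:riesz}}{\le}C_\nu c_\beta\int_0^\infty v^{\beta-1}\int\widehat\kappa(q)\,\delta^de^{-\pi u(v)^2|q|^2}\dd q\dd v\\
&\stackrel{\eqref{eq:Gfourier}}{=}C_\nu c_\beta\int_0^\infty v^{\beta-1}\Bigl(\frac\delta{u(v)}\Bigr)^dF(u(v))\dd v\\
&\stackrel{\eqref{eq:record}}{\le}C_\nu c_\beta F(\delta)\,\delta^\beta\int_0^\infty\frac{v^{\beta-1}}{(1+v^2)^{\gamma/2}}\dd v.
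\end{align*}
The last integral is finite because $0<\beta<\gamma$. Division by $F(\delta)$ proves \eqref{eq:upper}.
\end{proof}

\begin{corollary}\label{cor:cover}
Let $\delta$ be given by Lemma~\ref{lem:kernel}. Suppose that $H\subset\Z^r$ is finite and $|z-z'|^2\le\Lambda$ for all $z,z'\in H$. Then every compact set $Y\subset\R^d$ satisfies
\begin{equation}\label{eq:mass}
\nu(T(H)+Y)^2\le C_1e^\pi e^{\pi\eta\Lambda}N(Y,\delta)\,\delta^\beta.
\end{equation}
\end{corollary}
\begin{proof}
Cover $Y$ by $N=N(Y,\delta)$ closed sets $Y_j$ of diameter at most $\delta$. Partition $T(H)+Y$ into Borel sets $W_j\subset T(H)+Y_j$. Two points of $W_j$ differ by $T(z-z')+y$ with $z,z'\in H$ and $|y|\le\delta$. By \eqref{eq:lower}, \eqref{eq:upper} and the positivity of $\Phi$,
\[
e^{-\pi\eta\Lambda-\pi}\sum_{j=1}^N\nu(W_j)^2\le C_1\delta^\beta.
\]
The Cauchy--Schwarz inequality gives \eqref{eq:mass}.
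\end{proof}

\section{Symmetric sets of constant ratio}\label{sec:cantor}
Throughout this section $d=1$, $\theta=1/\xi>2$ and $s=\log2/\log\theta$. The set $E_\xi$ has diameter less than one and satisfies \eqref{eq:cover} with this $s$. Each $x\in E_\xi$ has a unique digit sequence $(z_k(x))$, depending continuously on $x$. We apply Lemma~\ref{lem:kernel} with
\begin{equation}\label{eq:Tn}
T_n:\Z^n\to\R,\qquad T_nb=\sum_{k=1}^nb_k\xi^k.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cantor}(1)]
Let $\nu$ be a probability measure on $E_\xi$ with decay exponent $\beta>0$. Then $\beta\le s<1$. Choose $\gamma\in(\beta,1)$ and $\eta>0$ with
\begin{equation}\label{eq:eta}
1+\eta^{-1/2}<\theta^{1-\gamma}.
\end{equation}
Apply Lemma~\ref{lem:kernel} to $T_n$ with $\delta_0=\xi^n$. By \eqref{eq:Theta}, \eqref{eq:range} and \eqref{eq:eta}, the resulting $\delta$ tends to zero as $n\to\infty$. Let $\ell$ be the least integer with $\xi^\ell\le\delta$. Then $\ell\le n$, $\delta<\xi^{\ell-1}$, and $\ell\to\infty$.

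For $x,x'\in E_\xi$ we have
\[
x-x'=\sum_{k\le\ell}\bigl(z_k(x)-z_k(x')\bigr)\xi^k+y,\qquad|y|\le\xi^\ell\le\delta.
\]
If $p_k=\nu(\{z_k=1\})$, the mean of $(z_k(x)-z_k(x'))^2$ under $\nu\otimes\nu$ is $2p_k(1-p_k)\le1/2$. Hence \eqref{eq:lower}, Jensen's inequality and \eqref{eq:upper} give
\[
e^{-\pi-\pi\eta\ell/2}\le\iint\Phi(x-x')\dd\nu(x)\dd\nu(x')\le C_1\xi^{(\ell-1)\beta}.
\]
Letting $n\to\infty$, we obtain $\beta\log\theta\le\pi\eta/2$. Taking the infimum over the admissible $\gamma$ and $\eta$ yields
\begin{equation}\label{eq:implicit}
\beta\log\theta\le\frac{\pi}{2(\theta^{1-\beta}-1)^2}.
\end{equation}

Since $\theta^\beta\le2$, this first gives $\beta\log\theta\le2\pi/(\theta-2)^2$. For $\theta\ge4$ it follows that $\theta^{1-\beta}=\theta(1+O(\theta^{-2}))$. A second use of \eqref{eq:implicit} gives $\beta\log\theta\le(\pi/2+O(\xi))\xi^2$. For $2<\theta<4$, the assertion follows from $\beta\le s$ if $C$ is large enough.
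\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cantor}(2)]
Let $\theta$ satisfy the conclusion of Lemma~\ref{lem:energy}, and let $0<\sigma<\sigma(\theta)$. Let $\mu$ be the measure on $E_\xi$ with independent fair digits. Write $|q|=\lambda\theta^{n+1}$ with $1\le\lambda<\theta$. The inequality $\cos^2(\pi x)\le e^{-\pi^2\|x\|^2}$ gives, for $n\ge n_0$,
\[
|\widehat\mu(q)|^2=\prod_{k\ge1}\cos^2(\pi q\xi^k)
\le\exp\Bigl(-\pi^2\sum_{j=1}^n\|\lambda\theta^j\|^2\Bigr)
\stackrel{\eqref{eq:energy}}{\le}e^{-\pi^2\sigma^2n}.
\]
Thus $\mu$ has decay exponent $\pi^2\sigma^2/\log\theta$. Letting $\sigma\to\sigma(\theta)$, we obtain
\[
\dimF E_\xi\ge\frac\pi{2e}\,\frac{(\theta-\sqrt e)^2}{(\theta+1)^4\log\theta}
\]
for almost every $\theta>2$. This implies the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cantor}(3)]
We use only that $\theta$ is an algebraic integer, of degree $h$ say, whose other conjugates have modulus at most one.

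\emph{A bound for $\Theta$.} Fix $\eta>0$, and let $\kappa$ be the measure \eqref{eq:kappa} for $T_n$. Formula \eqref{eq:Gfourier} shows that $G_u(x)\le G_u(0)$. Letting $u\to0$ gives $\kappa(\{x\})\le\kappa(\{0\})$ for every $x$.

For large $n$, the vectors $b$ with $\max_k|b_k|\le n$ carry at least half of the total weight in \eqref{eq:kappa}. For these vectors, the algebraic integer $\theta^nT_nb=\sum_kb_k\theta^{n-k}$ has modulus at most $n\theta^n$, and its images under the other embeddings have modulus at most $n^2$. A nonzero algebraic integer has norm at least one in modulus. Two distinct numbers of this form therefore differ by at least $(2n^2)^{1-h}$, and there are $O(n^{2h}\theta^n)$ of them. Consequently
\begin{equation}\label{eq:ThetaSalem}
\Theta(T_n,\eta)=O(n^{2h}\theta^n)\qquad(n\to\infty).
\end{equation}

\emph{The contradiction.} Suppose that a probability measure $\nu$ on $E_\xi$ has decay exponent $\beta\in(0,s)$. Since $s<1$, we have $(s-\beta)/(1-\beta)<s$. Choose $\gamma\in(\beta,1)$ and $a>1/(1-\gamma)$ with $a(s-\beta)<s$, and put $a'=(a-1/(1-\gamma))/2>0$. These choices do not depend on $\eta$.

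Apply Lemma~\ref{lem:kernel} to $T_n$ with $\delta_0=\xi^{an}$. By \eqref{eq:range} and \eqref{eq:ThetaSalem}, $\xi^{an}\le\delta\le\xi^{a'n}$ for large $n$. Now $E_\xi=T_n(\{0,1\}^n)+\xi^nE_\xi$, and $N(\xi^nE_\xi,\delta)=O(\max\{1,(\xi^n/\delta)^s\})$. Corollary~\ref{cor:cover}, with $\Lambda=n$, gives
\[
1\le C'e^{\pi\eta n}\max\{\delta^\beta,\xi^{ns}\delta^{\beta-s}\}
\le C'e^{\pi\eta n}\max\bigl\{\xi^{a'\beta n},\xi^{(s-a(s-\beta))n}\bigr\},
\]
with $C'$ independent of $n$. If $\eta$ is small enough, the right-hand side tends to zero, which is impossible.
\end{proof}

\section{The dimension gap}\label{sec:gap}
We return to an arbitrary self-similar system on $\R^d$. The following inequality does not assume subexponential growth. We write $x_+=\max\{x,0\}$.

\begin{proposition}\label{prop:gap}
Let $K$ be a compact set satisfying \eqref{eq:cover}. Let $\nu$ be a probability measure with decay exponent $\beta\in(0,d)$, and suppose that
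\begin{equation}\label{eq:charge}
c_0:=\inf_{n\ge1}\nu\Bigl(\bigcup_{|w|=n}f_w(K)\Bigr)>0.
\end{equation}
Then, for every $L\ge1$,
\begin{equation}\label{eq:gap}
\beta L\log(1/\rho_*)\le2\log g_L+2\pi+\frac{m^L(s-\beta)_+}{d-\beta}\log2.
\end{equation}
\end{proposition}
\begin{proof}
Fix $L$ and $\gamma\in(\beta,d)$. For $n\ge1$, apply Lemma~\ref{lem:geometry}, with $r=nm^L$. By \eqref{eq:charge}, one of the classes satisfies
\[
\nu(T(H)+BK)\ge c_0g_L^{-n}.
\]
Let $\rho\le\rho_*^{nL}$ be the ratio of $B$. Apply Lemma~\ref{lem:kernel} to this $T$, with
\[
\eta=1,\qquad\delta_0=\rho\,2^{-r/(d-\gamma)}.
\]
By \eqref{eq:Theta} we have $\Theta\le2^r$, so \eqref{eq:range} gives $1\le\rho/\delta\le2^{r/(d-\gamma)}$. In particular,
\[
N(BK,\delta)=N(K,\delta/\rho)\le C_K(\rho/\delta)^s.
\]
Corollary~\ref{cor:cover} applies with $\Lambda=2n$, by \eqref{eq:class}. It gives
\begin{align*}
c_0^2g_L^{-2n}
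&\le C_1C_Ke^\pi e^{2\pi n}\rho^\beta(\rho/\delta)^{s-\beta}\\
&\le C_1C_Ke^\pi e^{2\pi n}\rho_*^{nL\beta}\,2^{nm^L(s-\beta)_+/(d-\gamma)}.
\end{align*}
The constants $c_0,C_1,C_K$ do not depend on $n$. Take logarithms, divide by $n$, and let $n\to\infty$. Letting $\gamma$ decrease to $\beta$ then gives \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0<D<d$. By subexponential growth, there is $L$ with
\begin{equation}\label{eq:L}
\tfrac12DL\log(1/\rho_*)\ge2\log g_L+2\pi+1.
\end{equation}
Put $c=\min\{D/2,(d-D)m^{-L}\}$. We claim that $\dimF\nu\le D-c$ whenever the probability measure $\nu$ has the following property: for every $s>D$, some compact set $K$ satisfies \eqref{eq:cover} and \eqref{eq:charge}.

If not, $\nu$ has a decay exponent $\beta\in(D-c,D)$. Apply Proposition~\ref{prop:gap} and let $s$ decrease to $D$. Since $\beta>D/2$, inequalities \eqref{eq:gap} and \eqref{eq:L} give
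\[
1\le\frac{m^L(D-\beta)}{d-\beta}\log2<\frac{m^Lc}{d-D}\le1.
\]
This contradiction proves the claim.

For the assertion about sets, take $D=\dimH E$ and $K=E$. Condition \eqref{eq:cover} holds for every $s>D$ by Section~\ref{sec:cover}. The union in \eqref{eq:charge} is $E$ itself. Hence $\nu(E)>0$ implies $\dimF\nu\le D-c$, and in particular $\dimF E\le D-c$.

For a self-similar measure $\mu$, take $D=\dim\mu$. For $s>D$, Section~\ref{sec:cover} provides a compact set $K$ satisfying \eqref{eq:cover}, with $\mu(K)>0$. Iteration of the defining identity gives $\mu=\sum_{|w|=n}p_w(f_w)_*\mu$, where $p_{i_1\cdots i_n}=p_{i_1}\cdots p_{i_n}$. Therefore
\[
\mu\Bigl(\bigcup_{|w|=n}f_w(K)\Bigr)\ge\sum_{|w|=n}p_w\,\mu(K)=\mu(K).
\]
Thus \eqref{eq:charge} holds, and the claim gives $\dimF\mu\le D-c$.
\end{proof}

\begin{remark}\label{rem:limits}
Both restrictions on the dimension in Theorem~\ref{thm:main} are necessary, since a point and a cube are self-similar Salem sets. Three questions are not decided here. We do not know whether a self-similar set of dimension $d$ and Lebesgue measure zero can be a Salem set. For $d\ge3$ the numbers $g_L$ can grow exponentially, and then \eqref{eq:gap} need not give a gap. Finally, the leading constants in parts (1) and (2) of Theorem~\ref{thm:cantor} differ by the factor $e$, and we have not determined the exact almost-sure constant.
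\end{remark}

\end{document}
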